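\documentclass[a4paper,12pt]{article}

\usepackage{amsthm,amssymb,amsmath,amsfonts}

\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{defi}[assumption]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[assumption]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[assumption]{Lemma}
\newtheorem{coro}[assumption]{Corollary}
\newtheorem{theorem}[assumption]{Theorem}
\newtheorem{proposition}[assumption]{Proposition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
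\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fr}{\mathfrak}
\newcommand{\iw}[1]{[\![#1]\!]}

\begin{document}

\title{$\Lambda$-adic Galois cohomology and the non-abelian weak Leopoldt
conjecture over $\PGL_2$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, a totally real number field $F$ and a totally imaginary
quadratic extension $K/F$, with quadratic character $\delta$. Choose an
embedding $\overline\Q\hookrightarrow\overline\Q_p$ and a large enough finite
extension $E$ of $\Q_p$, with ring of integers $\cO$. Throughout, $S$ is a
finite set of places of $F$ which contains the places above $p$ and $\infty$
and every place where $K$ or one of the representations considered is ramified.
If $L/F$ is an algebraic extension unramified outside $S$, then $G_{L,S}$ is
the Galois group over $L$ of the maximal such extension.

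Let $r:G_{F,S}\to\GL_m(\cO)$ be the $p$-adic member of a compatible system
which is regular, odd essentially self-dual and strongly irreducible. We call
such a representation \emph{admissible}; see \S\ref{CS} for the precise
definition. The trivial character, the representations attached to elliptic
curves and to Hilbert newforms of regular algebraic weight without complex
multiplication, and their symmetric powers are all admissible. Write $\ad r$
for $\End(E^m)$ with the conjugation action. One expects that
\begin{equation}\label{NAL}
H^2(G_{L,S},\ad r)=0
\end{equation}
for every number field $L$ as above. For $m=1$ this is Leopoldt's conjecture.
For general $r$ of geometric origin it is a case of a conjecture of Jannsen
\cite{Ja}. It is a non-abelian form of Leopoldt's conjecture, since it implies
that the deformation space of $r|_{G_{L,S}}$ has the dimension suggested by
Mazur \cite{Maz}. When $m>1$, the general results towards \eqref{NAL} come from
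the Taylor--Wiles method \cite{Al,NT,Th,AHTW}, and require $L$ to be totally
real or CM.

If $L_\infty/F$ is a $p$-adic Lie extension, the \emph{weak Leopoldt
conjecture} for a representation $M$ over $L_\infty$ is the statement
\begin{equation}\label{WL}
H^2(G_{L_\infty,S},M/T)=0,
\end{equation}
where $T\subseteq M$ is a stable lattice. It is the basic hypothesis in the
structure theory of the Iwasawa modules of $M$. By a theorem of Iwasawa, it
holds if $L_\infty$ contains both the cyclotomic $\Z_p$-extension and the field
cut out by $M$. See \cite{Ve} for these facts and \cite{Kl} for criteria which
assume the vanishing of a $\mu$-invariant.

The extensions studied here contain no $\Z_p$-extension of a number field. Let
\[\rho:G_{F,S}\longrightarrow\GL_2(\cO)\]
be a second admissible representation, and let $F_\infty$ be the field cut out
by its projectivization. Thus
\[G:=\Gal(F_\infty/F)\subseteq\PGL_2(\cO)\]
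is a $p$-adic Lie group with semisimple Lie algebra, of dimension $d\geq3$.
When $\rho$ comes from an elliptic curve, $F_\infty$ is the $\PGL_2$-extension
considered in \cite{CSS}. Choose an open normal uniform subgroup $G_1$ of $G$,
put $G_n:=G_1^{p^{n-1}}$, and let $F_n$ be the fixed field of $G_n$. If $p$ is
odd and $G=\PGL_2(\Z_p)$, we take the $G_n$ to be the principal congruence
subgroups. Set $K_n:=KF_n$ and $K_\infty:=KF_\infty$. For large $n$ these
fields are neither totally real nor CM.

For an embedding $\tau:F\to\overline\Q$, let $w_\tau\geq1$ be the difference
between the two $\tau$-Hodge--Tate numbers of $\rho$. For a Hilbert newform of
weight $(k_\tau)_\tau$ we have $w_\tau=k_\tau-1$. Our first result needs one
condition relating $r$ and $\rho$.

\begin{assumption}\label{ass}
For every $\tau$, the $\tau$-Hodge--Tate numbers of $r$ are pairwise
incongruent modulo $w_\tau$.
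\end{assumption}

The condition is empty if $m=1$. For any given $r$, it holds as soon as the
$w_\tau$ are large enough.

The purpose of this paper is to prove \eqref{WL} for $\ad r$ over these
extensions, and hence \eqref{NAL} over their layers up to an error which saves
a power of the degree. Nothing is assumed about $p$, about the residual
representations or about $\mu$-invariants.

\begin{theorem}\label{th-A}
Let $r$ and $\rho$ satisfy Assumption \ref{ass}, and let $(L_n)_{n\leq\infty}$
be either $(F_n)_{n\leq\infty}$ or $(K_n)_{n\leq\infty}$. Then the weak
Leopoldt conjecture \eqref{WL} holds for $\ad r$ over $L_\infty$, and
\[\dim_E H^2(G_{L_n,S},\ad r)=O\bigl([L_n:\Q]^{1-1/d}\bigr)
\qquad(n\to\infty).\]
\end{theorem}

If $\rho$ comes from an elliptic curve, then $w_\tau=1$ and Assumption
\ref{ass} allows only $m=1$. Letting $r$ vary $p$-adically removes the
assumption, at the cost of finitely many exceptions.

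\begin{theorem}\label{th-B}
Let $\rho$ be any admissible representation of dimension two. Consider a
$p$-adic Hida family of elliptic cusp forms whose members of weight at least
two have no complex multiplication. Then the conclusions of Theorem \ref{th-A}
hold for all but finitely many specializations $r$ of the family, restricted to
$G_{F,S}$.
\end{theorem}

A version for families in several variables is Theorem \ref{th-family}. The two
theorems have the following consequences.

\begin{coro}\label{coro-intro}
Let $r$ be as in Theorem \ref{th-A}, or be one of the specializations for which
the conclusion of Theorem \ref{th-B} holds.
\begin{enumerate}
\item The universal deformation ring of $r|_{G_{K_n,S}}$ in characteristic zero
has dimension
\[\tfrac12m^2[K_n:\Q]+O\bigl([K_n:\Q]^{1-1/d}\bigr).\]
\item Suppose that $p$ is odd and $G=\PGL_2(\Z_p)$. For a primitive character
$\psi$ modulo $p^n$ with $n\geq2$, let $\sigma_\psi$ be the associated
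principal series representation of $\Gal(F_n/F)$, which is irreducible of
dimension $p^{n-1}(p+1)$. Then
$\dim H^2(G_{F,S},\ad r\otimes\sigma_\psi)$ is bounded independently of $n$ and
$\psi$.
\end{enumerate}
\end{coro}

For example, take $F=\Q$ and let $\rho$ be attached to Ramanujan's form
$\Delta$. Then $w_\tau=11$, and $G=\PGL_2(\Z_p)$ for $p\neq2,3,5,7,23,691$ by
\cite{SD}. For these primes, both parts apply to the Tate module of every
elliptic curve over $\Q$ without complex multiplication, and to its first ten
symmetric powers.

\begin{rem}
For $m=1$, Theorem \ref{th-A} says that the Leopoldt defect of $L_n$ is
$O([L_n:\Q]^{1-1/d})$, whereas Waldschmidt's theorem \cite{Wa} bounds it by
half the unit rank. A proof of the algebraic independence of $p$-adic
logarithms, with Leopoldt's conjecture as a consequence, has recently been
announced. We know that work only through the account in \cite{ATG}, and we do
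not use it. It would supersede the case $m=1$ of our results. For $m>1$ the
tower does not in general trivialize $\ad r$, and the group in \eqref{NAL} has
no description in terms of units. In this case we know of no earlier general
bound which is better than linear in $[L_n:\Q]$.
\end{rem}

The proofs use the cohomology group $\Y$ in degree two with coefficients in a
module of measures on $G$. As in the theory of Greenberg and Stevens \cite{GS},
integration against polynomials gives specialization maps. The module $\Y$
therefore interpolates two families of twists of $\ad r$: those by Artin
representations of $G$, and those by
$W_k=\Sym^{2k}\rho\otimes\det\rho^{-k}$. Our theorems concern the first family,
where the Taylor--Wiles method is not available. The second family occurs in
the adjoint of $r\otimes\Sym^k\rho$, where potential automorphy \cite{BLGGT}
and the theorems of Newton and Thorne \cite{NT,Th} apply. For a commutative
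group, one finite specialization shows that an Iwasawa module is torsion. This
fails for semisimple groups, as the augmentation ideal shows \cite{BH}. The
Control Theorem \ref{control} shows that infinitely many values of $k$ suffice.

The passage between finite levels and large weights has been used before in the
opposite direction, to deduce bounds in large weight from the torsion of an
Iwasawa module. See Coates and Kim \cite{CK} for Galois cohomology over tori,
and Marshall \cite{Mar} and Fu \cite{Fu} for arithmetic groups. The idea of
bringing potential automorphy to bear on conjectures of Leopoldt type appears
in work of Khare and Thorne \cite{KT}.

We do not prove the exact vanishing \eqref{NAL} over the fields $L_n$, and our
argument does not make the implied constants or the exceptions in Theorem
\ref{th-B} explicit. It would be interesting to know whether $\Y$ is
pseudo-null up to local contributions, and whether the results of \cite{AHTW}
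allow one to remove self-duality when the base field is CM.

\section{Automorphy and Galois cohomology}\label{section-2}

\subsection{Compatible systems}\label{CS}

We use weakly compatible systems in the sense of \cite{BLGGT}. Such a system
$\cR=\{r_\lambda\}$ consists of semisimple representations of $G_F$, indexed by
the finite places $\lambda$ of a coefficient field. They have the same
Frobenius polynomials outside a finite set of places. Each $r_\lambda$ is de
Rham at the places above the residue characteristic of $\lambda$, and
crystalline at those which lie outside the finite set. The $\tau$-Hodge--Tate
numbers do not depend on $\lambda$. Coefficient fields are taken inside
$\overline\Q$ and enlarged when necessary, so that our embedding singles out
the \emph{$p$-adic member} of each system.

\begin{defi}\label{def-adm}
A weakly compatible system $\cR=\{r_\lambda\}$ is \emph{admissible} if it has
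the following properties.
\begin{enumerate}
\item It is \emph{regular}: for each $\tau$, the $\tau$-Hodge--Tate numbers are
distinct.
\item It is \emph{odd essentially self-dual}: there are a sign $\epsilon$, a
weakly compatible system of characters $\nu_\lambda$ and, for each $\lambda$, a
perfect pairing $B$ on the space of $r_\lambda$, such that
\[B(y,x)=\epsilon B(x,y),\qquad
B(\sigma x,\sigma y)=\nu_\lambda(\sigma)B(x,y),\qquad\nu_\lambda(c)=\epsilon\]
for all $\sigma\in G_F$ and all complex conjugations $c$.
\item It is \emph{strongly irreducible}: each $r_\lambda$ is absolutely
irreducible on every open subgroup of $G_F$.
\end{enumerate}
\end{defi}

These properties are preserved by restriction to a totally real extension of
$F$. In rank two, (3) forces $\epsilon=-1$, so that $\nu_\lambda$ is the
determinant. For the compatibility properties of the systems attached to
Hilbert newforms, see \cite[Theorem 2.1.1]{BLGGT}.

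Let $r$ be an admissible representation. We enlarge $E$ so that $B$ is defined
over $E$, and write $X\mapsto X^\dagger$ for the adjoint with respect to $B$.
This involution commutes with $G_F$, which gives a decomposition
\[\ad r=\ad^+r\oplus\ad^-r,\qquad\ad^\pm r:=\{X:X^\dagger=\pm X\}.\]
In rank two, $\ad^+r$ consists of the scalars and $\ad^-r$ of the matrices of
trace zero.

\begin{rem}\label{rem-irr}
An admissible $r$ is absolutely irreducible on $G_{L(\zeta_{p^\infty})}$ for
every number field $L\supseteq F$. Indeed, let $H$ be the identity component of
the Zariski closure of the image of $r$. It acts irreducibly, so it is
reductive, its centre acts by scalars, and its derived group acts irreducibly.
The group $G_{L(\zeta_{p^\infty})}$ contains the commutator subgroup of $G_L$,
so the Zariski closure of its image contains the derived group of $H$.
\end{rem}

\subsection{Twists by symmetric powers}\label{SP}

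Let $\cV=\{\rho_\lambda\}$ be the admissible system whose $p$-adic member is
$\rho$. For $k\geq0$, let $W_k$ be the $\cO$-module of homogeneous polynomials
of degree $2k$ in the two coordinates of a column vector $v$, with the right
action
\[(P|g)(v):=\det(g)^{-k}P(gv),\qquad g\in\GL_2(\cO).\]
Scalars act trivially, so $G$ acts on $W_k$. Any right $G$-module is regarded
as a Galois module by letting $\sigma$ act through the inverse of its image in
$G$. With this convention,
\[W_k\otimes E\simeq\Sym^{2k}\rho\otimes\det\rho^{-k}.\]

\begin{lemma}\label{lem-tensor}
Let $\cR$ be admissible and let $k\geq1$. If $\cR\otimes\Sym^k\cV$ is regular,
then it is admissible.
\end{lemma}

\begin{proof}
The system $\Sym^k\cV$ satisfies condition (2) of Definition \ref{def-adm} with
sign $(-1)^k$ and multiplier $\det\rho_\lambda^k$, and this condition is
preserved by tensor products.

To prove (3), fix $\lambda$ and let $H$ be the identity component of the
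Zariski closure of the image of $r_\lambda\oplus\rho_\lambda$. As in Remark
\ref{rem-irr}, $H$ is reductive and the Lie algebra of its derived group acts
irreducibly on $r_\lambda$ and on $\rho_\lambda$. Write this semisimple Lie
algebra as $\fr s\oplus\fr h$, where $\fr h$ is the kernel of $\rho_\lambda$
and $\rho_\lambda$ identifies $\fr s$ with $\fr{sl}_2$. Then
$r_\lambda\simeq\Sym^a\boxtimes\,r'$ for some $a\geq0$ and some irreducible
representation $r'$ of $\fr h$, and
\[r_\lambda\otimes\Sym^k\rho_\lambda\simeq(\Sym^a\otimes\Sym^k)\boxtimes r'.\]
If $a\geq1$, the weight $a+k-2$ occurs twice in $\Sym^a\otimes\Sym^k$. A
maximal torus of $H$ then has a repeated weight on the tensor product, and so
does every cocharacter of $H$. But the $\tau$-Hodge--Tate grading is functorial
and compatible with tensor products, so after extension of scalars it is given
by a cocharacter of $H$. This contradicts regularity. Hence $a=0$, and the
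tensor product is irreducible under $H$.
\end{proof}

\subsection{Adjoint Selmer groups}\label{ASG}

We need three results on automorphic Galois representations. In the last two,
$L$ is an imaginary CM field with maximal totally real subfield $L^+$, and $u$
is the $p$-adic representation attached to a regular algebraic, cuspidal,
polarizable automorphic representation of $\GL_t(\mathbb A_L)$.

\begin{itemize}
\item[(A)] An irreducible, regular, odd essentially self-dual weakly compatible
system over $F$ becomes, over some finite totally real Galois extension of $F$,
the system attached to a regular algebraic, cuspidal, polarizable automorphic
representation. This is \cite[Theorem 5.4.1]{BLGGT}.

\item[(B)] If $u|_{G_{L(\zeta_{p^\infty})}}$ is irreducible, then
$H^1_f(L^+,\ad u)=0$. This is the main theorem of \cite{Th}, which extends
\cite{NT}. Here the action on $\ad u$ is extended to $G_{L^+}$ as in \cite[\S
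1]{NT}. Given a complex conjugation $c$, there is a perfect symmetric pairing
for which $\langle\sigma x,c\sigma c\,y\rangle$ equals $\langle x,y\rangle$
times a character of $\sigma\in G_L$. Then $c$ acts by $X\mapsto-X^*$, where
$X^*$ is the adjoint of $X$ for this pairing.

\item[(C)] For every finite place $w$ of $L$ we have $H^0(L_w,\ad u(1))=0$.
Indeed, local-global compatibility holds at all finite places \cite{C1,C2}, and
the local components of a cuspidal representation are generic. By \cite[Lemma
1.1.3]{Al}, the Weil--Deligne representation of $u$ at $w$ has no non-zero
morphism to its first Tate twist.
\end{itemize}

The deduction of the next statement from (B) and (C) is standard; compare
\cite{Al}.

\begin{proposition}\label{prop-H2}
Let $u$ be an admissible representation of $G_{F,S}$ and put
$N:=\ad^-u\oplus(\ad^+u\otimes\delta)$. Then $H^2(G_{F,S},N)=0$.
\end{proposition}

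\begin{proof}
Let $t$ be the dimension of $u$. For a complex conjugation $c$, define
$\langle x,y\rangle:=B(x,u(c)y)$. This pairing is symmetric because
$\nu(c)=\epsilon$, and it satisfies
$\langle\sigma x,c\sigma c\,y\rangle=\nu(\sigma)\langle x,y\rangle$. The
corresponding adjoint is $X^*=u(c)X^\dagger u(c)$. Therefore $c$ acts on $N$ by
$X\mapsto-X^*$. In particular,
\begin{equation}\label{minus}
\dim N^{c=-1}=t(t+1)/2.
\end{equation}

By (A), $u$ is automorphic over a totally real extension $F'$ of $F$. Put
$L:=KF'$, so that $L^+=F'$. The quadratic base change \cite{AC} to $L$ is
regular algebraic and polarizable, and it is cuspidal because $u|_{G_L}$ is
irreducible. A strongly irreducible representation has no non-trivial
self-twist, so by Schur's lemma the pairing in (B) is a multiple of the one
just defined. Thus the $G_{F'}$-module in (B) is $N$. By (B) and Remark
\ref{rem-irr} we have $H^1_f(F',N)=0$. Restriction is injective in
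characteristic zero, so $H^1_f(F,N)=0$. This means that
\begin{equation}\label{inj}
H^1(G_{F,S},N)\hookrightarrow
\bigoplus_{v\in S,\ v\nmid\infty}H^1(F_v,N)/H^1_f(F_v,N).
\end{equation}

The module $N$ is self-dual. By (C) and local duality, $H^2(F_v,N)=0$ for every
finite place $v$. Write $h_v:=\dim H^0(F_v,N)$. If $v\nmid p$, both
$H^1(F_v,N)$ and $H^1_f(F_v,N)$ have dimension $h_v$. If $v\mid p$, the local
Euler characteristic formula, \cite[Corollary 3.8.4]{BK} and the regularity of
$u$ give
\begin{align*}
\dim H^1(F_v,N)&=h_v+[F_v:\Q_p]\,t^2,\\
\dim H^1_f(F_v,N)&=h_v+[F_v:\Q_p]\,t(t-1)/2.
\end{align*}
It follows from \eqref{inj} that $\dim H^1(G_{F,S},N)\leq[F:\Q]\,t(t+1)/2$.

The $G_K$-invariants of $N$ are the scalars, on which $G_F$ acts by $\delta$,
so $H^0(G_{F,S},N)=0$. By \eqref{minus} and the global Euler characteristic
formula,
\[\dim H^1(G_{F,S},N)-\dim H^2(G_{F,S},N)=[F:\Q]\,t(t+1)/2.\]
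Hence $H^2(G_{F,S},N)=0$.
\end{proof}

\begin{coro}\label{coro-H2}
Let $r$ be the $p$-adic member of an admissible system $\cR$, and let $k\geq1$
be such that $\cR\otimes\Sym^k\cV$ is regular. Then
\[H^2(G_{F,S},\ad^-r\otimes W_k\otimes\delta^k)=
H^2(G_{F,S},\ad^+r\otimes W_k\otimes\delta^{k+1})=0.\]
\end{coro}

\begin{proof}
The representation $u:=r\otimes\Sym^k\rho$ is admissible by Lemma
\ref{lem-tensor}. By the Clebsch--Gordan formula,
$\ad\Sym^k\rho=\bigoplus_{i=0}^kW_i\otimes E$. The $i$-th summand is generated
under $\fr{sl}_2$ by $e^i$, where $e$ is the endomorphism of $\Sym^k\rho$
induced by a non-zero nilpotent element of $\fr{sl}_2$. Since $e^\dagger=-e$,
the involution $\dagger$ acts on this summand by $(-1)^i$. So for
$\varepsilon=\pm$, the module $\ad^\varepsilon r\otimes W_k$ is a direct
summand of $\ad^{(-1)^k\varepsilon}u$. Both modules in the statement are
therefore direct summands of the module $N$ of Proposition \ref{prop-H2}.
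\end{proof}

\section{$\Lambda$-adic Galois cohomology}\label{section-3}

\subsection{Iwasawa algebras}\label{IA}

Let $\cI$ be a local integral domain which contains a power series ring
$\cO\iw{X_1,\dots,X_s}$ and is finite over it. The case $\cI=\cO$ is allowed.
Denote by $\cX(\cI)$ the set of continuous $\cO$-algebra homomorphisms
$\kappa:\cI\to\overline\Q_p$. The image of $\kappa$ generates a finite
extension $E_\kappa$ of $E$, whose ring of integers we denote by $\cO_\kappa$.
Every non-zero element of $\cI$ divides a non-zero element of
$\cO\iw{X_1,\dots,X_s}$, so it has non-zero image under some $\kappa$. Set
\[\Lambda:=\cI\iw G,\qquad\Lambda_1:=\cI\iw{G_1}.\]
We view the elements of $\Lambda$ as $\cI$-valued measures on $G$. Each
$\kappa$ induces a homomorphism $\Lambda\to\cO_\kappa\iw G$, denoted by the
same letter.

Recall the following results of Lazard; see \cite[Theorem 7.24 and Corollary
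7.25]{DDMS}. The Iwasawa algebra over $\Z_p$ of a uniform group is left and
right Noetherian. If $\mathbb F$ is a finite field of characteristic $p$ and
$g_1,\dots,g_d$ is a minimal set of generators of $G_1$, then
\begin{equation}\label{graded}
\operatorname{gr}\mathbb F\iw{G_1}\simeq\mathbb F[x_1,\dots,x_d],
\end{equation}
where the filtration is by powers of the maximal ideal and $x_i$ is the symbol
of $g_i-1$. In particular, each $\cO_\kappa\iw{G_1}$ is a domain.

\begin{lemma}\label{lem-domain}
The ring $\Lambda_1$ is a left and right Noetherian domain.
\end{lemma}

\begin{proof}
It is finite over the Iwasawa algebra of $\Z_p^s\times G_1$, hence Noetherian.
Let $\mu,\mu'\in\Lambda_1$ be non-zero. Choose a non-zero value of each
measure, and a point $\kappa$ at which the product of these two values does not
vanish. Then $\kappa(\mu)$ and $\kappa(\mu')$ are non-zero, so
$\kappa(\mu\mu')\neq0$.
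\end{proof}

Thus $\Lambda_1$ has a skew field of fractions. A left $\Lambda$-module is
called \emph{torsion} if each of its elements is killed by a non-zero element
of $\Lambda_1$. We use the same term for modules over $\cO_\kappa\iw G$.

\subsection{Cohomology with coefficients in measures}\label{LC}

Let $\M$ be a finitely generated $\cI$-module with a continuous linear action
of $G_{F,S}$. Put $M_\kappa:=\M\otimes_{\cI,\kappa}E_\kappa$, and let
\[\D:=\M\otimes_\cI\Lambda\]
be the module of $\M$-valued measures on $G$. The ring $\Lambda$ acts on $\D$
by left multiplication. An element $\sigma\in G_{F,S}$ with image $\bar\sigma$
in $G$ acts by $x\otimes\mu\mapsto\sigma x\otimes\mu\bar\sigma^{-1}$. The two
actions commute, so
\[\Y:=H^2(G_{K,S},\D)\]
is a left $\Lambda$-module, with a commuting action of $\Gal(K/F)=\{1,c\}$. For
$\eta\in\{1,\delta\}$, set $\Y^\eta:=\Y/(c-\eta(c))\Y$. The kernel of
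$\Y\to\Y^1\oplus\Y^\delta$ is killed by $2$.

\begin{proposition}\label{prop-spec}
For every finitely generated right $\Lambda$-module $Q$, there is a natural
isomorphism
\[Q\otimes_\Lambda\Y\simeq H^2(G_{K,S},\M\otimes_\cI Q),\]
compatible with $\Gal(K/F)$. The $\Lambda$-module $\Y$ is finitely generated.
\end{proposition}

\begin{proof}
The cohomology of $G_{K,S}$ with coefficients in a finite module of $p$-power
order is finite. It vanishes in degrees above two, because $K$ is totally
imaginary; see \cite[\S 8.3]{NSW}. Continuous cohomology therefore commutes
with inverse limits of such modules, and $H^2$ is right exact on these limits.

Choose a presentation $\Lambda^a\to\Lambda^b\to Q\to0$. Tensoring with $\D$
gives an exact sequence $\D^a\to\D^b\to\M\otimes_\cI Q\to0$ of compact Galois
modules. Applying $H^2$ gives the isomorphism. If $\fr m$ is the maximal ideal
of $\Lambda_1$, the case $Q=\Lambda/\fr m\Lambda$ shows that $\Y/\fr m\Y$ is
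finite. As $\Y$ is compact, the topological Nakayama lemma shows that it is
finitely generated.
\end{proof}

The ring $\Lambda$ acts on the right of $W_k\otimes\cI$ by integration:
\[P|\mu:=\int_GP|g\;d\mu(g).\]
Take $Q=W_k\otimes\cO_\kappa$ in Proposition \ref{prop-spec}, invert $p$, and
pass to the $\eta$-eigenspace of $\Gal(K/F)$. This gives the
\emph{specialization isomorphism}
\begin{equation}\label{spec}
(W_k\otimes E_\kappa)\otimes_\Lambda\Y^\eta\simeq
H^2(G_{F,S},M_\kappa\otimes W_k\otimes\eta).
\end{equation}

\begin{rem}\label{rem-lattice}
The field $F_\infty$ is totally imaginary, since $\rho(c)$ is not scalar for
any complex conjugation $c$. So $H^2$ is right exact on $p$-primary modules
over both $F_\infty$ and $K_\infty$. It follows that, over these fields,
\eqref{WL} does not depend on the lattice $T$.
\end{rem}

\subsection{The Control Theorem}\label{sec-control}

We keep the notation of \S\ref{LC}. As before, $(L_n)_{n\leq\infty}$ is either
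$(F_n)_{n\leq\infty}$ or $(K_n)_{n\leq\infty}$.

\begin{theorem}\label{control}
Suppose that for each $\eta\in\{1,\delta\}$ there are infinitely many integers
$k$ such that
\[H^2(G_{F,S},M_{\kappa_k}\otimes W_k\otimes\eta)=0\]
for some $\kappa_k\in\cX(\cI)$. Then $\Y$ is torsion. Moreover, there is a
non-zero $\alpha\in\cI$ such that the following hold whenever
$\kappa(\alpha)\neq0$.
\begin{enumerate}
\item The weak Leopoldt conjecture holds for $M_\kappa$ over $L_\infty$.
\item $\dim H^2(G_{L_n,S},M_\kappa)=O([L_n:\Q]^{1-1/d})$, where the implied
constant may depend on $\kappa$.
\end{enumerate}
\end{theorem}

We prove this in \S\ref{proof-control}. The argument rests on two facts about
$G$, which are established in \S\ref{section-prop-1} and
\S\ref{section-prop-2}.

\subsection{The action of a measure in large weight}\label{section-prop-1}

The next result is in the spirit of the theorem of Ardakov and Wadsley
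\cite{AW} that Verma modules are faithful over Iwasawa algebras. In our setting
it has an elementary proof.

\begin{proposition}\label{prop-faithful}
Let $\mu\in\Lambda$ be non-zero. Then $\mu$ acts by a non-zero endomorphism on
$W_k\otimes\cI$ for all sufficiently large $k$.
\end{proposition}

\begin{proof}
Choose $\kappa$ with $\kappa(\mu)\neq0$. It is enough to prove the statement
for $\kappa(\mu)$, so after enlarging $E$ we may assume that $\cI=\cO$.

Let $E'$ be the unramified cubic extension of $E$, with ring of integers
$\cO'$. Choose $\xi\in\cO'$ whose reduction does not lie in the residue field
of $E$. For $g=\left(\begin{smallmatrix}a&b\\a'&b'\end{smallmatrix}\right)$ in
$\GL_2(\cO)$, the element $a'\xi+b'$ is a unit. We may therefore define
continuous functions on $G$ by
\[z(g):=\frac{a\xi+b}{a'\xi+b'}\in\cO',\qquad
j(g):=\frac{(a'\xi+b')^2}{\det g}\in(\cO')^\times.\]
Since $\xi$ has degree three over $E$, it is not fixed by any non-trivial
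element of $\PGL_2(E)$. Hence $z$ is injective, and it is a homeomorphism from
$G$ onto a compact subset of $E'$. For $P\in W_k\otimes E'$ we have
\begin{equation}\label{integral}
(P|\mu)(\xi,1)=\int_Gj(g)^kP(z(g),1)\,d\mu(g).
\end{equation}

Choose a continuous function $f:G\to\cO$ and an integer $l\geq1$ such that
$\int f\,d\mu\not\equiv0\pmod{p^l}$. The group $(\cO'/p^l)^\times$ is finite,
so the functions $fj^{-k}$, for $k\geq0$, fall into finitely many classes
modulo $p^l$. By the $p$-adic Weierstrass theorem \cite{Ka}, polynomials are
dense in the continuous $E'$-valued functions on $z(G)$. Consequently there is
an integer $D$ with the following property: for every $k$ there is a polynomial
$Q_k$ over $E'$, of degree at most $D$, such that
\[Q_k(z(g))\equiv f(g)j(g)^{-k}\pmod{p^l\cO'}\qquad\text{for all }g\in G.\]
If $2k\geq D$, let $P\in W_k\otimes E'$ be the homogeneous polynomial with
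$P(z,1)=Q_k(z)$. By \eqref{integral},
\[(P|\mu)(\xi,1)\equiv\int_Gf\,d\mu\not\equiv0\pmod{p^l\cO'}.\]
So $\mu$ does not annihilate $W_k\otimes E'$, and hence does not annihilate
$W_k$.
\end{proof}

\subsection{Coinvariants of torsion modules}\label{section-prop-2}

The following estimate goes back to Harris \cite{Ha}. We include the short
proof.

\begin{lemma}\label{lem-growth}
If $Y$ is a finitely generated torsion $\cO\iw G$-module, then
\[\dim_E(Y_{G_n}\otimes E)=O(p^{n(d-1)}).\]
\end{lemma}

\begin{proof}
As a module over $R:=\cO\iw{G_1}$, $Y$ is a quotient of a finite sum of modules
$R/R\mu$ with $\mu\neq0$. So it suffices to treat one such module. Dividing
$\mu$ by a power of a uniformizer does not change the dimension in question. We
may thus assume that $\mu$ has non-zero image $\bar\mu$ in
$\mathbb F\iw{G_1}$, where $\mathbb F$ is the residue field of $\cO$. The
dimension is then at most that of
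$\mathbb F[G_1/G_n]/\mathbb F[G_1/G_n]\bar\mu$ over $\mathbb F$.

Put $q:=p^{n-1}$. In $\mathbb F[G_1/G_n]$ we have $(g_i-1)^q=g_i^q-1=0$. By
\eqref{graded}, the graded module attached to the quotient above is a quotient
of
\[\mathbb F[x_1,\dots,x_d]/(\operatorname{gr}\bar\mu,x_1^q,\dots,x_d^q).\]
Let $x_1^{e_1}\cdots x_d^{e_d}$ be the leading monomial of
$\operatorname{gr}\bar\mu$ for some monomial order. The last ring is spanned by
the monomials which have all exponents less than $q$ and are not divisible by
this leading monomial. There are at most $(e_1+\dots+e_d)q^{d-1}$ of them.
\end{proof}

\subsection{Proof of the Control Theorem}\label{proof-control}

We first show that $\Y$ is torsion. It is enough to do so for each $\Y^\eta$.
Put
\[\Y^\eta(k):=(W_k\otimes\cI)\otimes_\Lambda\Y^\eta,\]
which is a finitely generated $\cI$-module. By \eqref{spec} and the hypothesis,
for infinitely many $k$ its fibre at the point $\kappa_k$ is zero. For these
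$k$, Nakayama's lemma shows that $\Y^\eta(k)$ is a torsion $\cI$-module.

Let $\phi:\Y^\eta\to\Lambda$ be a homomorphism of left $\Lambda$-modules. It
induces an $\cI$-linear map
\[\Y^\eta(k)\longrightarrow W_k\otimes\cI,\qquad
P\otimes y\longmapsto P|\phi(y).\]
The target is free over $\cI$, so this map is zero for infinitely many $k$. By
Proposition \ref{prop-faithful}, $\phi(y)=0$ for every $y$. Thus
\begin{equation}\label{hom}
\Hom_\Lambda(\Y^\eta,\Lambda)=0.
\end{equation}
Suppose that $\Y^\eta$ is not torsion. Then it has a non-zero
$\Lambda_1$-linear map to the skew field of fractions of $\Lambda_1$. Since
$\Y^\eta$ is finitely generated, multiplication on the right by a common
denominator gives a non-zero $\Lambda_1$-linear map
$\phi_1:\Y^\eta\to\Lambda_1$. The formula
\[\phi(y):=\sum_{g\in G/G_1}g\,\phi_1(g^{-1}y)\]
then defines a non-zero $\Lambda$-linear map to
$\Lambda=\bigoplus_gg\Lambda_1$, contrary to \eqref{hom}. Therefore $\Y$ is
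torsion.

Choose generators $y_1,\dots,y_b$ of $\Y$ over $\Lambda_1$, and non-zero
measures $\mu_i\in\Lambda_1$ with $\mu_iy_i=0$. Let $\alpha_i\in\cI$ be a
non-zero value of $\mu_i$, and set $\alpha:=\alpha_1\cdots\alpha_b$. Fix
$\kappa$ with $\kappa(\alpha)\neq0$. Each $\kappa(\mu_i)$ is non-zero, so
$\cO_\kappa\otimes_\cI\Y$ is a torsion $\cO_\kappa\iw G$-module. Let $T$ be the
image of $\M\otimes_\cI\cO_\kappa$ in $M_\kappa$, and put
\[Y:=H^2(G_{K,S},T\otimes_{\cO_\kappa}\cO_\kappa\iw G).\]
By Proposition \ref{prop-spec} and the right exactness of $H^2$, this is a
quotient of $\cO_\kappa\otimes_\cI\Y$. So $Y$ is finitely generated and
torsion. In the rest of the proof we apply Proposition \ref{prop-spec} with
$(\cO_\kappa,T)$ in place of $(\cI,\M)$.

To prove (2), take $Q=\cO_\kappa[G/G_n]$. By Shapiro's lemma, $Y_{G_n}$ is a
sum of $[K\cap F_n:F]$ copies of $H^2(G_{K_n,S},T)$. The degree $[K_n:\Q]$ has
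order of magnitude $p^{nd}$, so Lemma \ref{lem-growth} gives (2) for $K_n$. The
bound for $F_n$ follows, because restriction from $F_n$ to $K_n$ is injective
on the cohomology of $M_\kappa$.

To prove (1), let $C$ be the module of continuous functions from $G$ to
$E_\kappa/\cO_\kappa$. It is the Pontryagin dual of $\cO_\kappa\iw G$, and as a
right module it is a union of finite submodules. Passing to the direct limit in
Proposition \ref{prop-spec} gives
\[C\otimes_{\cO_\kappa\iw G}Y\simeq H^2(G_{K,S},T\otimes C).\]
By Shapiro's lemma, the right side is a sum of $[K\cap F_\infty:F]$ copies of
$H^2(G_{K_\infty,S},M_\kappa/T)$. To see that the left side is zero, take
$f\in C$ and $y\in Y$, and choose a non-zero $\mu\in\cO_\kappa\iw{G_1}$ with
$\mu y=0$. Left multiplication by $\mu$ is injective on $\cO_\kappa\iw G$, so
by duality $C\mu=C$. Writing $f=f'\mu$, we obtain
$f\otimes y=f'\otimes\mu y=0$. This proves (1) over $K_\infty$.

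Finally, restriction and corestriction show that
$H^2(G_{F_\infty,S},M_\kappa/T)$ is killed by $2$. This group is also divisible,
by the right exactness noted in Remark \ref{rem-lattice}. So it is zero, and
the proof of Theorem \ref{control} is complete. \qed

\section{The weak Leopoldt conjecture}\label{section-4}

\subsection{A fixed representation}

\begin{proof}[Proof of Theorem \ref{th-A}]
Let $\cR$ be the system containing $r$, with $\tau$-Hodge--Tate numbers
$h_{\tau,1},\dots,h_{\tau,m}$. Up to a common translation, the
$\tau$-Hodge--Tate numbers of $\cR\otimes\Sym^k\cV$ are
\begin{equation}\label{HT}
h_{\tau,i}+jw_\tau,\qquad1\leq i\leq m,\quad0\leq j\leq k.
\end{equation}
Under Assumption \ref{ass} they are distinct for every $k$, so Corollary
\ref{coro-H2} applies for all $k\geq1$.

Take $\cI=\cO$, so that $\cX(\cI)$ consists of the inclusion of $\cO$ in
$\overline\Q_p$. Let $\M$ be a stable lattice in $\ad^+r$ or in $\ad^-r$. For
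each $\eta$, Corollary \ref{coro-H2} gives the vanishing required in Theorem
\ref{control} for all $k\geq1$ of one parity. Conclusions (1) and (2) of that
theorem therefore hold for $\ad^+r$ and for $\ad^-r$. By Remark
\ref{rem-lattice}, they hold for the direct sum $\ad r$.
\end{proof}

\subsection{Families of representations}

Let $\cI$ be as in \S\ref{IA}. Let $\T$ be a finitely generated torsion-free
$\cI$-module of generic rank two, with a continuous linear action of $G_{F,S}$.
Put $r_\kappa:=\T\otimes_{\cI,\kappa}E_\kappa$.

\begin{defi}
We say that $\T$ has \emph{enough classical points} if, for every integer $N$,
the following set is Zariski dense in $\cX(\cI)$: the set of $\kappa$ such that
$r_\kappa$ is admissible of dimension two and, for every $\tau$, its two
$\tau$-Hodge--Tate numbers differ by more than $N$.
\end{defi}

\begin{theorem}\label{th-family}
Let $\rho$ be any admissible representation of dimension two, and suppose that
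$\T$ has enough classical points. Then there is a non-zero $\alpha\in\cI$ such
that the conclusions of Theorem \ref{th-A} hold for $r_\kappa$ whenever
$\kappa(\alpha)\neq0$.
\end{theorem}

\begin{proof}
Choose a non-zero $\alpha_0\in\cI$ such that $\T[1/\alpha_0]$ is free. Let $\M$
be the module of $\cI$-linear endomorphisms of $\T$ of trace zero. If
$\kappa(\alpha_0)\neq0$, then $r_\kappa$ has dimension two and
$\ad r_\kappa=M_\kappa\oplus E_\kappa$.

Let $k\geq1$. By hypothesis there is a point $\kappa_k$, with
$\kappa_k(\alpha_0)\neq0$, such that $r_{\kappa_k}$ is admissible and its
$\tau$-Hodge--Tate numbers differ by more than $kw_\tau$ for all $\tau$. The
numbers \eqref{HT} are then distinct. Since $M_{\kappa_k}=\ad^-r_{\kappa_k}$,
Corollary \ref{coro-H2} gives
\[H^2(G_{F,S},M_{\kappa_k}\otimes W_k\otimes\delta^k)=0.\]
So Theorem \ref{control} applies to $\M$. Let $\alpha$ be the product of
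$\alpha_0$ and the element which it provides. If $\kappa(\alpha)\neq0$, both
conclusions hold for the summand $M_\kappa$ of $\ad r_\kappa$. They hold for
the summand $E_\kappa$ by the case $m=1$ of Theorem \ref{th-A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-B}]
By \cite{Hi}, a Hida family gives a module $\T$ as above over a ring $\cI$
which is finite over $\cO\iw X$. The family has classical members of
arbitrarily large weight $l$. Their Galois representations are admissible,
because these members have no complex multiplication, and their Hodge--Tate
numbers differ by $l-1$. They are isomorphic to the corresponding $r_\kappa$
wherever $\T$ is locally free, since they are irreducible and have the same
traces.

By the Weierstrass preparation theorem, a non-zero element of $\cI$ vanishes at
only finitely many points of $\cX(\cI)$. It follows that $\T$ has enough
classical points, and that Theorem \ref{th-family} excludes only finitely many
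$\kappa$.
\end{proof}

\subsection{Relations with deformation rings and Artin twists}

Let $r$ be as in Corollary \ref{coro-intro}. We enlarge $E$ so that $r$ is
defined over $E$.

\begin{proof}[Proof of Corollary \ref{coro-intro}]
(1) The restriction of $r$ to $G_{K_n,S}$ is absolutely irreducible, so its
deformations to Artinian local $E$-algebras with residue field $E$ are
pro-represented by a ring $R_n$. Put $h^i:=\dim H^i(G_{K_n,S},\ad r)$. By
obstruction theory (see \cite{Maz}, and \cite[\S 9]{Ki} for characteristic
zero),
\[h^1-h^2\leq\dim R_n\leq h^1.\]
Since $h^0=1$ and $K_n$ is totally imaginary, the global Euler characteristic
formula gives $h^1-h^2=1+\frac12m^2[K_n:\Q]$. The bound on $h^2$ now proves (1).

(2) Here $d=3$, and $\sigma_\psi$ is induced from the character
$\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)\mapsto\psi(a)$ of
the upper triangular subgroup of $\PGL_2(\Z/p^n\Z)$. As $p$ is odd and
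$n\geq2$, the character $\psi^2$ is primitive. Mackey's formula then shows that
$\sigma_\psi$ is irreducible, and that $\sigma_\psi\simeq\sigma_{\psi'}$ only
if $\psi'=\psi^{\pm1}$. By Shapiro's lemma,
\[H^2(G_{F_n,S},\ad r)\otimes_E\overline\Q_p\simeq
\bigoplus_\sigma H^2(G_{F,S},\ad r\otimes\sigma)^{\oplus\dim\sigma},\]
where $\sigma$ runs over the irreducible representations of $\Gal(F_n/F)$.

The dimension of $H^2(G_{F,S},\ad r\otimes\sigma)$ does not change when
$\sigma$ is conjugated by $\Gal(\overline\Q_p/E)$. The order of $\psi$ is
divisible by $p^{n-1}$, so $\psi$ has at least $(p-1)p^{n-2}/[E:\Q_p]$
conjugates over $E$. These give at least half as many pairwise non-isomorphic
conjugates of $\sigma_\psi$. Therefore
\[\frac{(p-1)p^{n-2}}{2[E:\Q_p]}\cdot p^{n-1}(p+1)\cdot
\dim H^2(G_{F,S},\ad r\otimes\sigma_\psi)\leq\dim H^2(G_{F_n,S},\ad r).\]
The right side is $O(p^{2n})$, which proves (2).
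\end{proof}

\end{document}
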